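\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fix}{\operatorname{fix}}
\newcommand{\Po}{\operatorname{Po}}

\title{The threshold for bounded-degree spanning trees\\ in randomly perturbed graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to an additive constant, the average degree of a random perturbation needed to create all bounded-degree spanning trees. Specifically, there is $C=C(\Delta)$ such that if $G$ is an $n$-vertex graph with minimum degree at least $\alpha n\to\infty$, where $\alpha\le 1/3$, and $c\ge\log(1/\alpha)+\log\log(1/\alpha)+C$, then $G\cup\GG(n,c/n)$ asymptotically almost surely contains every $n$-vertex tree with maximum degree at most $\Delta$. The same proof shows that $\GG(n,p)$ contains all these trees at the Hamiltonicity threshold. The main tool is a lemma on spanning trees in random lifts, which also gives the same conclusion for random regular graphs of large constant degree.
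\end{abstract}

\section{Introduction}

By Dirac's theorem \cite{Dir52}, minimum degree $n/2$ forces a Hamilton cycle in an $n$-vertex graph. Koml\'os, S\'ark\"ozy and Szemer\'edi \cite{KSS95} showed that minimum degree $(1/2+o(1))n$ forces every spanning tree of bounded degree. Call an $n$-vertex graph \emph{$\Delta$-universal} if it contains every $n$-vertex tree with maximum degree at most $\Delta$. Throughout, $\Delta\ge2$ is fixed and logarithms are natural.

Random graphs become universal at a much lower density. The binomial random graph $\GG(n,c/n)$ has a Hamilton path \emph{asymptotically almost surely} (\emph{a.a.s.}) precisely when $c-\log n-\log\log n\to\infty$ (see \cite{KS83}). Hefetz, Krivelevich and Szab\'o \cite{HKS12} proved that $c=(1+\varepsilon)\log n$ suffices for a given bounded-degree tree, provided it has linearly many leaves or a bare path of linear length. Montgomery \cite{Mon19} proved $\Delta$-universality for $c=C(\Delta)\log n$. Recently Cohen Antonir, Lichev and Zhukovskii \cite{CLZ26} replaced $C(\Delta)$ by a large absolute constant.

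The model of Bohman, Frieze and Martin \cite{BFM03} lies between these two settings. One takes an arbitrary graph $G$ with minimum degree at least $\alpha n$ and adds a random graph $R\in\GG(n,c/n)$. For fixed $\alpha>0$, Krivelevich, Kwan and Sudakov \cite{KKS17} found $c=c(\alpha,\Delta)$ such that $G\cup R$ a.a.s.\ contains any one given spanning tree with maximum degree at most $\Delta$. B\"ottcher, Han, Kohayakawa, Montgomery, Parczyk and Person \cite{BHKMPP19} strengthened this to universality (see also \cite{HHPWWY}), and Joos and Kim \cite{JK20} treated trees of growing degree.

Much less is known about the correct value of $c$, or about sublinear minimum degree. Hahn-Klimroth, Maesaka, Mogge, Mohr and Parczyk \cite{HMMMP21} showed that $c=O(\alpha^{-(\Delta+1)}\log(1/\alpha))$ suffices for a single tree, even if $\alpha\to0$. They also observed that a positive answer to an open question on almost-spanning trees would reduce this to about $(\Delta+1)\log(1/\alpha)$. For Hamilton cycles, and $\alpha\to0$, Ma and Yan \cite{MY26} obtained $c=(1+\varepsilon)\log(1/\alpha)$. In this paper we find $c$ up to an additive constant, for all bounded-degree trees at once.

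\begin{thm}\label{thm:main}
There is $C=C(\Delta)$ such that the following holds. Let $\alpha=\alpha(n)\le1/3$ satisfy $\alpha n\to\infty$, let $G$ be a graph on $[n]$ with minimum degree at least $\alpha n$, and let $R\in\GG(n,c/n)$, where
\[
c\ge\log(1/\alpha)+\log\log(1/\alpha)+C.
\]
Then $G\cup R$ is a.a.s.\ $\Delta$-universal.
\end{thm}

For every $\alpha\le 1/20$ the theorem is false with $-1$ in place of $C$. Indeed, let $G=K_{a,n-a}$ with $a=\lceil\alpha n\rceil$. If $G\cup R$ has a Hamilton path, then the subgraph of $R$ induced on the larger side is covered by $a+1$ disjoint paths, so it has at most $2a+2$ vertices of degree one. For $c=\log(1/\alpha)+\log\log(1/\alpha)-1$, the expected number of such vertices is at least $(1-o(1))(1-\alpha)^2e\alpha n\ge2.4\alpha n$, and this number is concentrated by Chebyshev's inequality.

The same example shows that when $\alpha n$ is bounded, $C$ has to be replaced by a quantity tending to infinity. In that range $G$ is not needed at all.

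\begin{thm}\label{thm:gnp}
If $c-\log n-\log\log n\to\infty$, then $\GG(n,c/n)$ is a.a.s.\ $\Delta$-universal.
\end{thm}

Thus all bounded-degree spanning trees are present as soon as the Hamilton path is. Our method also applies to random regular graphs. To our knowledge, universality was previously known here only for growing degree (see \cite{HMMP25}).

\begin{thm}\label{thm:regular}
There is $d_0=d_0(\Delta)$ such that for every fixed $d\ge d_0$, a uniformly random $d$-regular graph on $[n]$ (with $dn$ even) is a.a.s.\ $\Delta$-universal.
\end{thm}

The main ingredient is a lemma about random lifts, in the sense of Amit and Linial \cite{AL02}.

\begin{defn}
Let $\Gamma$ be a directed multigraph, possibly with loops, whose arcs we call \emph{colours}. For each vertex $i$ of $\Gamma$ take a \emph{class} $Y_i$ of $N$ vertices, the classes being disjoint. A \emph{label} is a pair $\ell=(\gamma,r)$, where $\gamma$ is a colour and $r\in[k]$. For each label, with $\gamma$ going from $i$ to $i'$ say, choose an independent uniformly random bijection $\sigma_\ell:Y_i\to Y_{i'}$. The \emph{random $(k,N)$-lift} of $\Gamma$ is the digraph $H$ which has, for each $\ell$ and each $x$ in the domain of $\sigma_\ell$, an arc from $x$ to $\sigma_\ell(x)$ with label $\ell$ and colour $\gamma$.

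A \emph{$\Gamma$-tree} is an oriented tree whose vertices are partitioned into classes $X_i$ and whose arcs are coloured, subject to two conditions. An arc whose colour goes from $i$ to $i'$ must go from $X_i$ to $X_{i'}$, and two arcs of the same colour may not share a tail or share a head.
\end{defn}

\begin{lem}\label{lem:lift}
For every $g$ there is $k=k(g)$ such that the following holds. Let $\Gamma$ have at most $g$ vertices and at most $g$ arcs, let $H$ be its random $(k,N)$-lift, and let $Q$ be a fixed set of at most $g$ vertices of $H$. Then a.a.s.\ (as $N\to\infty$), every $\Gamma$-tree with $|X_i|=|Y_i\setminus Q|$ for all $i$ has an embedding in $H-Q$ that preserves classes, colours and directions.
\end{lem}

We prove Lemma~\ref{lem:lift} in Section~\ref{sec:lift} by a second moment argument. We expand a weighted count of copies of a tree $T$ in the Fourier basis of the symmetric group. Since the $\sigma_\ell$ are bijections, all contributions from subgraphs with a leaf cancel, and the $j$th level of the expansion has squared norm at most $(O(1)/k)^j$. Moreover this level depends on $T$ through only exponentially many (in $j$) linear parameters. That allows us to control all trees at once without a union bound. The lowest levels are handled by small subgraph conditioning, a method due to Robinson and Wormald \cite{RW94} (see also \cite{Jan95}). A second moment computation in a regular model was used earlier by Kahn, Lubetzky and Wormald \cite{KLW17} for cycle factors and combs.

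In Section~\ref{sec:coupling} we prepare to find a random lift inside $G\cup R$. Vertices with too few random edges are placed in the middle of paths of length two, and $G$ is needed only for about as many vertices as have degree at most one in $R$. In Section~\ref{sec:finish} we use these paths for tree vertices of degree at most two, and embed the rest of the tree with Lemma~\ref{lem:lift}.

\section{Proof of Theorem~\ref{thm:main}}

Theorem~\ref{thm:gnp} is proved alongside Theorem~\ref{thm:main}, and Theorem~\ref{thm:regular} is deduced at the end of Section~\ref{sec:lift}. We write $(a)_b=a(a-1)\cdots(a-b+1)$, and note that $(a)_b\ge(a/e)^b$ for integers $0\le b\le a$.

\subsection{Spanning trees in random lifts}\label{sec:lift}

In this subsection a \emph{tree} is a $\Gamma$-tree with $|X_i|=|Y_i\setminus Q|$ for all $i$, and $Y=\bigcup_iY_i$. The letter $K$ denotes a constant depending only on $g$, whose value may change from line to line. We take $k$ large in terms of $g$, and $N$ large in terms of $k$. Norms of functions of $H$ are $L^2$-norms.

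\subsubsection{Planting a tree}

Given a tree $T$, choose a uniformly random class-preserving bijection $\pi:V(T)\to Y\setminus Q$. Independently, for each colour $\gamma$, choose a uniformly random injection from the (at most $N$) arcs of colour $\gamma$ to $[k]\times[\lceil N/k\rceil]$. Give an arc the label $(\gamma,r)$ if its image has first coordinate $r$. The number $t_\ell$ of arcs with label $\ell$ is at most $N/4$, and
\begin{equation}\label{eq:labels}
\text{any $s$ given arcs receive given labels with probability at most }(e/k)^s.
\end{equation}
The images under $\pi$ of the labelled arcs are called \emph{planted}. Now choose each $\sigma_\ell$ uniformly among the bijections that contain the planted arcs with label $\ell$. Let $\Pr_T$ be the resulting distribution of $H$, and let $Z_T$ be its density with respect to the uniform distribution. If $Z_T(H)>0$ then $T$ embeds in $H-Q$. So we must show that a.a.s.\ $\min_TZ_T>0$.

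A \emph{$j$-pattern} is a sequence $F$ of $j$ distinct labelled arcs on $Y$ that can occur together in $H$. That is, the classes of their tails and heads agree with their labels, and arcs with the same label have distinct tails and distinct heads. Let $\one_F$ be the indicator of $F\subseteq H$. A $j$-pattern has $2j$ \emph{ends}, namely the tail and the head of each arc. A \emph{leaf} of $F$ is a vertex at which there is exactly one end.

Let $\mathcal G$ be the group of permutations of $Y$ that preserve the classes and fix $Q$ pointwise. A function of $H$, or of a pattern, is \emph{invariant} if it is invariant under $\mathcal G$. In particular $Z_T$ is invariant.

\subsubsection{Decomposing into levels}

Let $U_j$ be the span of the indicators of patterns with at most $j$ arcs. For a function $f$ of $H$, let $f^{\le j}$ be its orthogonal projection onto $U_j$, and put $f^{=j}=f^{\le j}-f^{\le j-1}$. Since $Z_T$ is a linear combination of indicators of copies of $T$, we have $Z_T^{=j}=0$ for $j\ge gN$.

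A function on $j$-patterns \emph{ignores} an end if its value does not change when only that end is moved. It is \emph{degenerate} if it is a linear combination of functions each of which ignores some end. If $F^-$ is obtained from $F$ by deleting an arc then, because the $\sigma_\ell$ are bijections,
\begin{equation}\label{eq:sumend}
\text{the sum of $\one_F$ over all positions of one end of that arc equals }\one_{F^-}.
\end{equation}
Hence $\sum_F\phi(F)\one_F\in U_{j-1}$ whenever $\phi$ is degenerate.

\begin{lem}\label{lem:level}
Let $j\ge1$, let $f$ be a function of $H$, and let $\psi$ be a function on $j$-patterns such that $F\mapsto\E[f\one_F]-\psi(F)$ is degenerate. Then
\[
\|f^{=j}\|^2\le\frac{N^j}{j!}\sum_F\psi(F)^2.
\]
\end{lem}

We use standard representation theory of $S_N$ (see \cite{Sag01}). The description of $U_j$ below is due, for a single permutation, to Ellis, Friedgut and Pilpel \cite{EFP11}.

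\begin{proof}
Identify each class with $[N]$, so that $H$ is a uniformly random element of a product of copies of $S_N$. Define $Af(F)=\E[f\one_F]$. The adjoint is $A^*\phi=\sum_F\phi(F)\one_F$, and $A^*A$ is convolution with the class function
\[
\Bigl(\sum_\ell\fix\sigma_\ell\Bigr)_j=j!\sum_{\sum_\ell j_\ell=j}\ \prod_\ell\frac{(\fix\sigma_\ell)_{j_\ell}}{j_\ell!},
\]
where $\fix$ counts fixed points. For a partition $\lambda$ of $N$, let $\bar\lambda$ be $\lambda$ without its first row, and call $|\bar\lambda|$ the \emph{level} of $\lambda$. The function $(\fix)_i$ is the character of the action on injective $i$-tuples. By Young's rule, it does not contain $\lambda$ if the level of $\lambda$ exceeds $i$, and it contains $\lambda$ with multiplicity $\dim\bar\lambda$ if the level equals $i$. In the latter case $\dim\lambda\le\binom Ni\dim\bar\lambda$, since a standard tableau is determined by its entries below the first row.

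The isotypic components are indexed by tuples $(\lambda^\ell)$, and the level of a tuple is the sum of the levels $j_\ell$ of its members. We see that $A^*A$ vanishes on components of level greater than $j$, and acts on a component of level $j$ as the scalar
\[
j!\prod_\ell\frac{\dim\bar\lambda^\ell}{j_\ell!\dim\lambda^\ell}\ge\frac{j!}{N^j}.
\]
As this holds for every $j$, the space $U_j$ is the sum of the components of level at most $j$.

Now let $u$ be the function of level $j$ with $A^*Au=f^{=j}$. Then $\|Au\|^2=\langle u,f^{=j}\rangle\le(N^j/j!)\|f^{=j}\|^2$. Also $u$ is orthogonal to $A^*(Af-\psi)\in U_{j-1}$. Therefore $\|f^{=j}\|^2=\langle Au,Af\rangle=\langle Au,\psi\rangle$, and the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\subsubsection{Cancelling the leaves}

\begin{lem}\label{lem:norm}
For every tree $T$ and every $j\ge1$ we have $\|Z_T^{=j}\|^2\le(K/k)^j$.
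\end{lem}

We first compute $\E[Z_T\one_F]=\Pr_T(F\subseteq H)$ for a $j$-pattern $F$. Let $a_i$ indicate that the $i$th arc of $F$ is planted. Let $o_i$ indicate that its tail is \emph{occupied}, meaning that it is the tail of a planted arc with the same label. Define $o_i'$ in the same way for its head. For $I\subseteq[j]$, let $b_\ell$ be the number of arcs in $I$ with label $\ell$. Put $\kappa_I=\prod_\ell1/(N-t_\ell)_{b_\ell}$, or $\kappa_I=0$ if a denominator vanishes. Each arc of $F$ that appears in $H$ is either planted or has both ends unoccupied, so
\begin{equation}\label{eq:exact}
\Pr\nolimits_T(F\subseteq H)=\sum_{I\subseteq[j]}\E\Bigl[\kappa_I\prod_{i\notin I}a_i\prod_{i\in I}(1-o_i)(1-o_i')\Bigr].
\end{equation}
Here the expectation is over $\pi$ and the labelling. On expanding the last product, every term that omits some $o_i$ or $o'_i$ gives an invariant function of $F$ that ignores an end. The remaining terms sum to
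\begin{equation}\label{eq:psi}
\psi_T(F)=\sum_{I\subseteq[j]}\E\Bigl[\kappa_I\prod_{i\notin I}a_i\prod_{i\in I}o_io_i'\Bigr].
\end{equation}

\begin{claim}\label{claim:psi}
For every $j$-pattern $F$ we have $0\le\psi_T(F)\le(K/(kN))^j$.
\end{claim}

\begin{proof}
If $F$ meets $Q$ then $\psi_T(F)=0$, so assume it does not. Fix $I$, let $v\le2j$ be the number of vertices of $F$, and let $F_I$ be the graph on these $v$ vertices formed by the arcs outside $I$. The $I$th term vanishes unless $F_I$ is a forest, in which case $F_I$ has $v-j+|I|$ components. A colour-preserving embedding of a component in $T$ is determined by the image of one vertex. So there are at most $N^{v-j+|I|}$ relevant possibilities for the restriction of $\pi^{-1}$ to $V(F)$, and each has probability at most $(2e/N)^v$.

Given this restriction, all $j$ tails of $F$ must be occupied, which prescribes the labels of $j$ distinct arcs of $T$. By \eqref{eq:labels} this has probability at most $(e/k)^j$. When it happens we have $b_\ell\le t_\ell\le N/4$ for all $\ell$, so $\kappa_I\le(2/N)^{|I|}$. Multiplying these bounds and summing over $I$ proves the claim.
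\end{proof}

For a set $S$ of ends of $F$, let $F^S$ be obtained by moving each end in $S$ to a new vertex of its own, in the same class and outside $Q$. For an invariant function $\phi$ define
\[
\partial\phi(F)=\sum_S(-1)^{|S|}\phi(F^S),
\]
where $\phi(F^S)=0$ if $Y\setminus Q$ has too few vertices to accommodate $F^S$. Each term with $S\ne\emptyset$ ignores the ends in $S$, so $\partial\phi-\phi$ is degenerate. If $F$ has a leaf outside $Q$, then adding its end to $S$ does not change $\phi(F^S)$, so $\partial\phi(F)=0$. By the same pairing of terms, if $\phi$ ignores an end and $j$ is fixed, then $\partial\phi=0$ for large $N$.

\begin{proof}[Proof of Lemma~\ref{lem:norm}]
We may assume $j<gN$, and we apply Lemma~\ref{lem:level} with $\psi=\partial\psi_T$. By Claim~\ref{claim:psi},
\begin{equation}\label{eq:dpsi}
|\partial\psi_T(F)|\le(K/(kN))^j.
\end{equation}
Moreover $\partial\psi_T$ is supported on patterns with no leaf outside $Q$. Such a pattern has at most $j$ vertices outside $Q$, so the number of them is at most
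\[
(gk)^j\binom{gN}{j}(j+g)^{2j}\le(KkNj)^j.
\]
Hence $\|Z_T^{=j}\|^2\le(N^j/j!)\,(KkNj)^j\,(K/(kN))^{2j}$, and the result follows from $j!\ge(j/e)^j$.
\end{proof}

\subsubsection{Treating all trees at once}

Suppose that functions $f_T$ have norm at most $\delta$ and lie in a subspace of $L^2$ with orthonormal basis $e_1,\dots,e_D$. Then $|f_T|\le\delta(\sum_ie_i^2)^{1/2}$ pointwise, so
\begin{equation}\label{eq:max}
\E\max_T|f_T|\le\delta\sqrt D.
\end{equation}

\begin{lem}\label{lem:dim}
As $T$ ranges over all trees, the functions $\psi_T$ on $j$-patterns span a space of dimension at most $D_j=K^j(2j+1)^{2gk}$. The same is true of the functions $Z_T^{=j}$.
\end{lem}

\begin{proof}
Consider the $I$th term of \eqref{eq:psi}, and condition on the restriction $\iota$ of $\pi^{-1}$ to $V(F)$. The probability of each $\iota$ does not depend on $T$. For $\iota$ to contribute, each end of $F$ must correspond to an arc of $T$ with the appropriate colour and direction, and this arc is then unique. These arcs form a subforest $T_0\subseteq T$ that has at most $2j$ arcs, has no isolated vertices, and contains the image of $\iota$.

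Whether $\iota$ can contribute is now determined by $F$, $I$ and the map $\iota:V(F)\to V(T_0)$. If it can, then the term demands a specific label on each arc of $T_0$ and imposes no other condition. Let $s_\ell$ be the number of arcs on which $\ell$ is demanded. The labelling is exchangeable within each colour, so the conditional expectation of the term is a number $w_T(\mathbf s,\mathbf b)$ that depends only on $T$, $\mathbf s=(s_\ell)$ and $\mathbf b=(b_\ell)$.

Group the maps $\iota$ according to $T_0$, and let $n_T(\theta)$ be the number of subforests of $T$ of coloured, oriented isomorphism type $\theta$. We obtain
\[
\psi_T=\sum_{\theta,\mathbf s,\mathbf b}n_T(\theta)\,w_T(\mathbf s,\mathbf b)\,\chi_{\theta,\mathbf s,\mathbf b},
\]
where the functions $\chi_{\theta,\mathbf s,\mathbf b}$ do not depend on $T$. There are at most $4^v$ unlabelled forests on $v$ vertices, so there are at most $K^j$ types $\theta$. There are at most $(2j+1)^{2gk}$ pairs $(\mathbf s,\mathbf b)$. This proves the first statement. For the second, Lemma~\ref{lem:level} shows that any linear relation among the $\psi_T$ also holds among the $Z_T^{=j}$.
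\end{proof}

Let $\Xi_J=\max_T|Z_T-Z_T^{\le J}|$. For large $k$, Lemmas~\ref{lem:norm} and \ref{lem:dim} together with \eqref{eq:max} give
\begin{equation}\label{eq:tail}
\E\,\Xi_J\le\sum_{j>J}(2j+1)^{gk}2^{-j}.
\end{equation}
This tends to zero as $J\to\infty$, uniformly in $N$.

\subsubsection{Conditioning on the short cycles}

Fix $J$. A \emph{cycle} is a connected pattern with exactly two ends at each of its vertices, with the order of its arcs disregarded. Loops and cycles of length two are included. For each isomorphism type $w$ of labelled cycle with length $|w|\le J$, let $\nu_w$ be the number of copies of $w$ in $H$, and put $m_w=1/|\mathrm{Aut}(w)|$. There are at most $(2gk)^j$ types of length $j$. Define
\[
\delta_w(T)=N^{|w|}\,\partial\psi_T(w),
\]
evaluated at any copy of $w$ that avoids $Q$. By \eqref{eq:dpsi}, $|\delta_w(T)|\le(K/k)^{|w|}\le1/2$.

Let $\mathcal E$ be the event that every pattern in $H$ with at most $J$ arcs has at least as many vertices outside $Q$ as it has arcs.

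\begin{claim}\label{claim:poisson}
Under $\Pr_T$, and uniformly in $T$, the event $\mathcal E$ holds a.a.s.\ and the vector $\nu=(\nu_w)$ is within $o(1)$ in total variation of a vector of independent Poisson variables with means $m_w(1+\delta_w(T))$. The same holds under the uniform distribution, with means $m_w$.
\end{claim}

\begin{proof}
For a $j$-pattern $F$, with $j$ fixed, put $p_T(F)=N^j\Pr_T(F\subseteq H)$. Counting the restrictions of $\pi^{-1}$ in \eqref{eq:exact}, as in Claim~\ref{claim:psi}, gives $p_T(F)=O(1)$. So the expected number of $j$-patterns in $H$ with fewer than $j$ vertices outside $Q$ is $O(1/N)$. In particular $\mathcal E$ holds a.a.s.

Suppose that $F$ avoids $Q$ and has a leaf. Apply \eqref{eq:sumend} to the leaf. All but $O(1)$ of its positions give a pattern in the orbit of $F$, so $p_T(F)=p_T(F^-)+o(1)$. Thus $p_T(F)=1+o(1)$ for forests avoiding $Q$. If $w$ is a cycle avoiding $Q$, then $w^S$ is a forest for every $S\neq\emptyset$, so $\partial p_T(w)=p_T(w)-1+o(1)$. On the other hand $\partial p_T=N^j\partial\psi_T$, since $\partial$ annihilates the other terms in the expansion of \eqref{eq:exact}. Therefore
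\[
p_T(w)=1+\delta_w(T)+o(1).
\]

Next we show that $p_T$ is multiplicative, up to $o(1)$, over vertex-disjoint patterns avoiding $Q$. Consider the $I$th term of \eqref{eq:exact}, where $F_I$ is a forest with $m$ components. Each $t_\ell$ has variance $O(N)$, so $N^{|I|}\kappa_I$ is within $o(1)$ in $L^1$ of the constant $\prod_{i\in I}(1-\E t_{\ell_i}/N)^{-1}$, where $\ell_i$ is the label of the $i$th arc. Among the $O(N^m)$ ways of embedding the components of $F_I$ separately in $T$, all but $O(N^{m-1})$ place them at pairwise distance at least two. The conditions on labels at different components then concern disjoint bounded sets of arcs, whose labels are asymptotically independent and uniform. So $N^j$ times the $I$th term is, up to $o(1)$, a product of bounded factors. There is one factor for each $i\in I$, and one for each component of $F_I$, depending only on $T$, that component and the ends of $F$ lying on it. Summing over $I$ gives multiplicativity.

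Finally consider a joint factorial moment $\E_T\prod_w(\nu_w)_{r_w}$. Tuples of cycles that meet each other or $Q$ contribute $O(1/N)$, by the first paragraph. The remaining tuples contribute $\prod_w(m_w(1+\delta_w(T)))^{r_w}+o(1)$. The method of moments, applied along any sequence of trees for which the $\delta_w(T)$ converge, proves the claim for $\Pr_T$. The uniform case is the same, as there $N^j\Pr(F\subseteq H)=1+o(1)$ for all $F$.
\end{proof}

\begin{claim}\label{claim:measurable}
On the event $\mathcal E$, the value of $Z_T^{\le J}$ is determined by $T$ and $\nu$.
\end{claim}

\begin{proof}
Let $\bar\one_F$ be the average of $\one_F$ over the orbit of $F$ under $\mathcal G$. The function $Z_T^{\le J}$ is invariant, so it is a linear combination of functions $\bar\one_F$ where $F$ has at most $J$ arcs. If $F$ has a leaf outside $Q$, then averaging \eqref{eq:sumend} expresses $\bar\one_F$ in terms of patterns with no more arcs and with fewer vertices outside $Q$. By induction, we need only consider patterns with no leaf outside $Q$.

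Such a pattern either has more arcs than vertices outside $Q$, or is a disjoint union of cycles avoiding $Q$. In the first case $\bar\one_F=0$ on $\mathcal E$. For the second, note that on $\mathcal E$ distinct cycles of total length at most $J$ are disjoint and avoid $Q$. So on $\mathcal E$ the function $\bar\one_F$ is a constant multiple of some product $\prod_w(\nu_w)_{r_w}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lift}]
For a vector $\mathbf x$ of non-negative integers, let $\mathcal A_{\mathbf x}=\mathcal E\cap\{\nu=\mathbf x\}$. By Claim~\ref{claim:poisson}, for fixed $\mathbf x$ and uniformly in $T$,
\[
\E[Z_T\mid\mathcal A_{\mathbf x}]=\frac{\Pr_T(\mathcal A_{\mathbf x})}{\Pr(\mathcal A_{\mathbf x})}=\Lambda_T(\mathbf x)+o(1),
\quad\text{where}\quad
\Lambda_T(\mathbf x)=\prod_w(1+\delta_w(T))^{x_w}e^{-m_w\delta_w(T)}.
\]
By Claim~\ref{claim:measurable}, $Z_T^{\le J}$ is constant on $\mathcal A_{\mathbf x}$. So on that event
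\begin{equation}\label{eq:lower}
Z_T\ge\Lambda_T(\mathbf x)-o(1)-\Xi_J-\E[\Xi_J\mid\mathcal A_{\mathbf x}].
\end{equation}

We now bound $\Lambda_T$ from below. Since $\log(1+\delta)\ge\delta-\delta^2$ for $|\delta|\le1/2$,
\[
-\log\Lambda_T(\mathbf x)\le\sum_{j\le J}\Bigl(\Bigl|\sum_{|w|=j}\delta_w(T)(x_w-m_w)\Bigr|+(K/k)^{2j}\sum_{|w|=j}x_w\Bigr).
\]
Let the $x_w$ be independent with distributions $\Po(m_w)$, and put $\rho_j=(2gk)^j(K/k)^{2j}$. The sum inside the absolute value has second moment at most $\rho_j$. It is a linear function of $\psi_T$, so as $T$ varies it stays in a space of dimension at most $D_j$. By \eqref{eq:max}, the maximum over $T$ of the right-hand side has expectation at most
\[
K'=\sum_{j\ge1}\bigl(\sqrt{D_j\rho_j}+\rho_j\bigr).
\]
For large $k$ this is finite, and it does not depend on $J$ or $N$.

Given $\varepsilon>0$, let $\eta=e^{-K'/\varepsilon}$, and use \eqref{eq:tail} to choose $J$ with $\E\,\Xi_J\le\varepsilon\eta/4$. By Markov's inequality and Claim~\ref{claim:poisson}, we have $\min_T\Lambda_T(\nu)\ge\eta$ with probability at least $1-\varepsilon-o(1)$. By Markov's inequality again, the last two terms of \eqref{eq:lower}, taken at $\mathbf x=\nu$, sum to more than $\eta/2$ with probability at most $\varepsilon$. Finally, with probability at least $1-\varepsilon-o(1)$, the event $\mathcal E$ holds and $\nu$ lies in a fixed finite set. So $\min_TZ_T\ge\eta/2-o(1)$ with probability at least $1-3\varepsilon-o(1)$. As $\varepsilon$ was arbitrary, the lemma follows.
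\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
Let $\Gamma$ be a single vertex with $\Delta$ loops, and let $Q=\emptyset$. A proper edge-colouring and an arbitrary orientation make any tree with maximum degree at most $\Delta$ into a $\Gamma$-tree. By Lemma~\ref{lem:lift}, the union of $k\Delta$ independent random permutations is a.a.s.\ $\Delta$-universal. Greenhill, Janson, Kim and Wormald \cite{GJKW02} proved that this model is contiguous to the $2k\Delta$-regular configuration model, so the same is true of a random $2k\Delta$-regular graph. An increasing property that holds a.a.s.\ for one fixed degree $d\ge3$ also holds a.a.s.\ for each larger fixed degree \cite[Section~9.5]{JLR00}.
\end{proof}

\subsection{Finding random choices in the perturbed graph}\label{sec:coupling}

Put $V=[n]$, $q=10\Delta$ and $N=\lceil n/(q+1)\rceil$. A \emph{cherry} is a path with two edges.

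\begin{defn}
A \emph{layout} consists of a partition $V=Y_0\cup\dots\cup Y_q$ with $|Y_0|=\dots=|Y_{q-1}|=N$, together with $N$ vertex-disjoint cherries in $G\cup R$, each having its centre in $Y_0$ and one endpoint in each of $Y_1$ and $Y_2$.
\end{defn}

Note that $N-q\le|Y_q|\le N$, so for large $n$ every class has size at least $n/(q+2)$.

\begin{lem}\label{lem:layout}
Fix $s\in\mathbb N$. Assume the hypotheses of Theorem~\ref{thm:main}, with $C$ large in terms of $\Delta$ and $s$, or those of Theorem~\ref{thm:gnp}, with $G$ empty. There is a random procedure that a.a.s.\ succeeds in producing a layout, together with vertices
\[
\xi(x,i,r)\in Y_i\qquad(x\notin Y_0,\ i\in[q],\ r\in[s]),
\]
each of which is equal to $x$ or adjacent to $x$ in $R$. Conditional on success and on the layout, these vertices are independent, and $\xi(x,i,r)$ is uniform on $Y_i$.
\end{lem}

The proof occupies the rest of this subsection. Constants, including those implicit in $O(\cdot)$, may depend on $\Delta$ and $s$ but not on $C$. Put
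\[
\mu=nce^{-c},\qquad\beta=e^{-c/(6q+12)},\qquad h=75(6q+12).
\]
By monotonicity we may assume that $c\le2\log n$, and that in Theorem~\ref{thm:main} $c$ equals the stated bound. In the setting of Theorem~\ref{thm:main} we then have $c\ge C$ and
\begin{equation}\label{eq:mu}
e^{-C}\alpha n\le\mu\le(C+2)e^{-C}\alpha n,
\end{equation}
so $\mu\to\infty$. In the setting of Theorem~\ref{thm:gnp} we have $\mu\to0$. In both settings $c$ is as large as we wish and $\beta n\to\infty$.

\subsubsection{Reserving random edges}

There is an absolute constant $c_0$ such that $R_0\in\GG(n,c_0/n)$ a.a.s.\ has a path on at least $n/2$ vertices \cite{AKS81}. Cut $2N$ disjoint cherries from this path. Use $N$ of them to form an initial layout with classes $Y_0^0,\dots,Y_q^0$, and call the other $N$ \emph{spare}.

Independently, give each vertex $x$ a Poisson process of rate one on $[0,\infty)$, and give each arrival a uniformly random \emph{target} in $V$. Put $t=(c-c_0)/2$, and join $x$ to the targets (other than $x$) of its arrivals up to time $t$. Each pair is joined independently with probability $1-e^{-2t/n}\le(c-c_0)/n$. So we may assume that $R$ contains these edges and $R_0$.

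The first $(2q+4)qs$ targets of $x$ are its \emph{probes}, and we allot $2q+4$ of them to each pair $(i,r)\in[q]\times[s]$. Let $\tau_x$ be the first time at which the subsequent targets include $hs$ in each of $Y_1^0,\dots,Y_q^0$. Split the first $hs$ of these targets in $Y_i^0$ into $s$ \emph{lists} of length $h$, one for each pair $(i,r)$. Let $B=\{x:\tau_x>t\}$. Considering the intervals $[0,t/2]$ and $(t/2,t]$ separately gives
\[
\Pr(x\in B)\le\Pr\bigl(\Po(t/2)<(2q+4)qs\bigr)+q\Pr\bigl(\Po(t/(2q+4))<hs\bigr)\le\beta/2.
\]
The $\tau_x$ are independent, with bounded means and variances. So for some constant $K_1$, a.a.s.
\begin{equation}\label{eq:typical}
|B|\le\beta n\qquad\text{and}\qquad\sum_x\tau_x\le K_1n.
\end{equation}
For each $x$, reveal the arrival times up to $\min\{\tau_x,t\}$, and the classes of the corresponding targets other than the probes. Assume that \eqref{eq:typical} holds. The probes of the vertices outside $B$ remain independent and uniform on $V$, and their list entries remain independent and uniform on the relevant classes. We do not look at them in the next step.

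\subsubsection{Covering the exceptional vertices}

\begin{claim}\label{claim:cherries}
There is a constant $K_2\ge1$ such that a.a.s.\ we can find disjoint cherries in $R$ centred at all vertices of $B$ outside a set $L$, where $|L|\le2K_2\mu$.
\end{claim}

\begin{proof}
Process the vertices $x\in B$ in turn. Let $U$ consist of $B$ and the endpoints chosen so far, so that $|U|\le3\beta n$. We look for two neighbours of $x$ outside $U$, and put $x$ in $L$ if we fail.

First examine the arrivals with target $x$ of the vertices $y\notin U$, during the intervals $(\tau_y,t]$. By the strong Markov property, their numbers are independent Poisson variables with means $(t-\tau_y)/n$. The sum $m$ of these means satisfies $t-K_1-1\le m\le t$. The probability that no $y$ has such an arrival is $e^{-m}$, and the probability that exactly one does is at most $2te^{-m}$.

Then examine the $d_x$ targets of $x$ itself up to time $t$. They are independent, and each lies in any given set of $|U|+1$ vertices with probability at most $(q+2)(3\beta+1/n)\le1/c$. If one neighbour has been found already, they fail to provide a second with probability at most $c^{-d_x}$. If none has been found, they fail to provide two with probability at most $c^{-d_x}+d_xc^{1-d_x}$. So, conditional on the past, $x$ is put in $L$ with probability at most
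\[
\varphi(d_x)=e^{-t+K_1+1}\bigl((1+2t)c^{-d_x}+d_xc^{1-d_x}\bigr).
\]
Define $d_x$ in the same way for all $x\in V$. Before any conditioning these are independent $\Po(t)$ variables, and
\[
\E\varphi(d_x)=e^{-t+K_1+1}(1+3t)e^{-t+t/c}\le K_2ce^{-c}
\]
for a suitable constant $K_2$. Take $L=\emptyset$ when \eqref{eq:typical} fails. Then
\[
\E2^{|L|}\le\E\prod_{x\in V}(1+\varphi(d_x))\le e^{K_2\mu}.
\]
If $\mu\to\infty$, this gives $\Pr(|L|>2K_2\mu)\le(e/4)^{K_2\mu}\to0$. If $\mu\to0$, it gives $\Pr(L\ne\emptyset)\le e^{K_2\mu}-1\to0$.
\end{proof}

We now modify the layout step by step. Some of its cherries will be \emph{protected}. We maintain a set $W$, initially empty, that contains the protected cherries and every vertex that has ever changed class.

To \emph{insert} a cherry $P$ that is disjoint from the protected ones, delete the (at most three) cherries of the layout that meet $P$, and add $P$ as a protected cherry. Restore the number of cherries to $N$, either by deleting one unprotected cherry or by adding at most two spare cherries that avoid $W\cup P$. Move the vertices of the added cherries into $Y_0,Y_1,Y_2$ as appropriate. The vertices that no longer lie in cherries of the layout take the places that this vacates in $Y_3,\dots,Y_q$. Finally, put the vertices of all deleted and added cherries into $W$.

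One insertion adds at most 18 vertices to $W$. We will always have $|W|\le90\beta n<N/2$, so the required unprotected and spare cherries exist. Insert all the cherries from Claim~\ref{claim:cherries}, and let $W_0$ be the resulting set $W$. Then $|W_0|\le18\beta n$.

\subsubsection{Repairing the layout}

Call a vertex $x\notin B$ \emph{unhappy} if one of its lists lies entirely in $W$. Our aim is to make every vertex of $L$, and every unhappy vertex, the centre of a protected cherry. As long as $|W|\le 90\beta n$ and $W$ is fixed independently of the lists, a given vertex is unhappy with probability at most
\begin{equation}\label{eq:unhappy}
qs\bigl(90(q+2)\beta\bigr)^h=O(e^{-75c}).
\end{equation}
In the setting of Theorem~\ref{thm:gnp}, a.a.s.\ $L$ is empty and no vertex is unhappy, so there is nothing to do.

Now consider the setting of Theorem~\ref{thm:main}, and let $u=\lceil2K_2\mu\rceil$. Then $u\to\infty$, $|L|\le u\le\beta n$ and $n/u\le e^c$. By \eqref{eq:mu}, if $C$ is large then $G$ has minimum degree at least $200u$.

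Nothing so far has depended on $G$. As in \cite{KKS17}, we may therefore permute the vertices at random and assume that $W_0$ is a uniformly random set of its size. Fix $200u$ neighbours in $G$ of each vertex. The probability that some vertex has at least $100u$ of these in $W_0$ is at most
\[
n\,2^{200u}(18\beta)^{100u}=n(72\beta)^{100u}=o(1).
\]
Indeed, if $c\le\frac12\log n$ then $u\ge\sqrt n$ and $72\beta\le1/2$, while otherwise $\beta\le n^{-1/(12q+24)}$ and $u\to\infty$. So we may assume that every vertex has at least $100u$ neighbours in $G$ outside $W_0$.

While there is a vertex $x$ that lies in $L$ or is unhappy, and that is not the centre of a protected cherry, select one and do the following.
\begin{enumerate}
\item If $x$ is an endpoint of a protected cherry with centre $x'$, remove the protection from that cherry. Then insert a cherry formed by $x'$ and two of its neighbours in $G$ outside $W$.
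\item Insert a cherry formed by $x$ and two of its neighbours in $G$ outside $W$.
\end{enumerate}
Abort as soon as $u$ unhappy vertices have been selected. A centre of a protected cherry keeps this status after every round, so there are at most $2u$ rounds. Hence $|W\setminus W_0|\le72u$ throughout. This shows that the required neighbours exist, and that $|W|\le90\beta n$.

If the process aborts, then there are a set $W'$ of size $72u$ and $u$ vertices each having a list inside $W_0\cup W'$. The set $W_0$ was chosen without examining the list entries. So by \eqref{eq:unhappy}, this has probability at most
\[
\binom n{72u}\binom nu\bigl(O(e^{-75c})\bigr)^u\le\bigl(O(e^{73c}e^{-75c})\bigr)^u\le2^{-u}=o(1).
\]
We conclude that a.a.s.\ the process ends with a layout $Y_0,\dots,Y_q$ in which every vertex outside $Y_0$ lies outside $B$ and is not unhappy.

\subsubsection{Restoring uniformity}

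Condition on the history of the process, including the values of all list entries that lie in the final set $W$. About the other list entries, this tells us only that they are not in $W$. They are therefore independent, and those from $Y_i^0$ are uniform on $Y_i^0\setminus W=Y_i\setminus W$. The probes of the vertices outside $B$ have not been examined at all.

Fix $x\notin Y_0$ and $(i,r)$, and let $A=Y_i\cap W$. Since $(2q+4)|A|\le n$, the probability that one of the $2q+4$ probes allotted to $(i,r)$ lies in $A$ is at least $(q+2)|A|/n\ge|A|/|Y_i|$. Using an extra independent coin, we can therefore accept the first such probe with total probability exactly $|A|/|Y_i|$. If a probe is accepted, let it be $\xi(x,i,r)$. Otherwise, let $\xi(x,i,r)$ be the first entry of the corresponding list that lies outside $W$.

The resulting vertex is uniform on $Y_i$, and different triples $(x,i,r)$ use independent randomness. Since $x\notin B$, all its probes and list entries arrived by time $t$, so each is equal to $x$ or adjacent to $x$ in $R$. This proves Lemma~\ref{lem:layout}. \qed

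\subsection{Completing the embedding}\label{sec:finish}

Let $\Gamma$ have vertex set $[q]$, with a colour $(i,i',a)$ from $i$ to $i'$ for all $i,i'\in[q]$ and $a\in[\Delta]$. Let $\Gamma'$ be obtained from $\Gamma$ by identifying the vertices $1$ and $2$, keeping all arcs distinct. Take $k=k(\Delta q^2)$ from Lemma~\ref{lem:lift}, and apply Lemma~\ref{lem:layout} with $s=6\Delta k$. Condition on success and on the layout.

Enlarge $Y_q$ to size $N$ by adding a set $Q$ of at most $q$ artificial vertices. Replace each $\xi(x,q,r)$, independently with probability $|Q|/N$, by a uniformly random element of $Q$. Give the artificial vertices independent uniform choices of their own. All choices are now independent and uniform on classes of size $N$.

We use the following theorem of Walkup \cite{Wal80}.

\begin{lem}\label{lem:walkup}
Suppose each vertex of two disjoint $N$-sets independently chooses two distinct uniformly random neighbours in the other set. Then the resulting bipartite graph a.a.s.\ has a perfect matching.
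\end{lem}

For each label $\ell$ whose colour goes from $i$ to $i'$, form a bipartite graph between a copy of $Y_i$ and a copy of $Y_{i'}$, using three choices of each vertex into the opposite class. As $s=6\Delta k$, no choice needs to be used twice. A.a.s.\ the three choices of each vertex include two distinct ones, so by Lemma~\ref{lem:walkup} each of these graphs a.a.s.\ has a perfect matching. Let $\sigma_\ell$ be a uniformly random one, or a uniformly random bijection if there is none.

The distribution of each bipartite graph is invariant under permutations of one side. So the $\sigma_\ell$ are independent uniform bijections, and they define a random $(k,N)$-lift $H$ of $\Gamma$. A.a.s.\ every arc of $H-Q$ that is not a loop is an edge of $R$. Identifying the two endpoints of each cherry turns $H$ into a random $(k,N)$-lift $H'$ of $\Gamma'$; a similar identification is used in \cite{KKS17}. We may assume that both $H$ and $H'$ satisfy the conclusion of Lemma~\ref{lem:lift}.

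Now let $T$ be any $n$-vertex tree with maximum degree at most $\Delta$. More than half of its vertices have degree at most two, so at least $n/4$ vertices have the same degree $r\in\{1,2\}$. Each of them is within distance two of at most $2\Delta$ other vertices. Since $4(2\Delta+1)<q+1$, we can greedily choose a set $X_0$ of $N$ of them at pairwise distance at least three.

Put one neighbour of each vertex of $X_0$ in $X_1$, and if $r=2$ put the other in $X_2$. Distribute the remaining vertices so that $|X_i|=|Y_i\setminus Q|$ for all $i\in[q]$. Orient $T$ arbitrarily and properly colour its edges with $[\Delta]$. If an arc of $T-X_0$ goes from $X_i$ to $X_{i'}$ and received $a\in[\Delta]$, give it the colour $(i,i',a)$.

If $r=1$, then $T-X_0$ is a $\Gamma$-tree, so it embeds in $H-Q$. The set $X_1$ is mapped onto $Y_1$, and the cherries attach the missing leaves.

If $r=2$, contract each vertex of $X_0$ together with its two neighbours. The result is a $\Gamma'$-tree, so it embeds in $H'-Q$. Each contracted vertex is mapped to a cherry. Send the three original vertices, from $X_1$, $X_0$ and $X_2$, to the vertices of that cherry in $Y_1$, $Y_0$ and $Y_2$ respectively. Colours record the classes before contraction, so every arc of $T-X_0$ is mapped to an arc of $H-Q$.

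In both cases $T\subseteq G\cup R$. This completes the proofs of Theorems~\ref{thm:main} and \ref{thm:gnp}. \qed

\section{Concluding Remarks}

We have located the threshold for bounded-degree spanning trees in randomly perturbed graphs up to an additive constant in the average degree. We have not determined that constant. The example after Theorem~\ref{thm:main} suggests that for $\alpha\to0$ it might be $-\log2+o(1)$, whatever the value of $\Delta$. Similarly, Theorem~\ref{thm:gnp} stops short of a hitting time result. Our coupling spends a constant amount of average degree, so a more economical one would be needed for either question.

The proof of Lemma~\ref{lem:lift} does not give an efficient algorithm for finding the trees, and it uses randomness in an essential way. In particular it does not settle the conjecture of Alon, Krivelevich and Sudakov \cite{AKS07} that every regular graph whose spectral ratio exceeds a large constant is $\Delta$-universal. Theorem~\ref{thm:regular} shows that the conclusion of this conjecture holds for almost all regular graphs of large fixed degree.

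\end{document}
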